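\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{settings}[theorem]{Settings}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{Positive $F$-signature, finite generation and splinters}
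\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
This paper answers two questions on the meaning of positive $F$-signature. First, it forces finite generation: over a strongly $F$-regular ring or a globally $F$-regular variety, every multi-section ring of Weil divisors is finitely generated, in all dimensions and all prime characteristics. The proof is effective, and shows that Fano varieties of fixed dimension with $F$-signature at least $\epsilon$ form a bounded family over $\mathbb Z$. Second, positivity does not follow from the splitting of all finite extensions. For every prime $p$ we construct a three-dimensional splinter with $F$-signature zero, and a finitely generated $\mathbb F_p$-algebra in which tight closure differs from plus closure. The tools are a determinant built from Frobenius splittings, and a connectedness theorem for finite covers of the plane blown up in nine points.
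\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The $F$-signature and its limits}
Let $R$ be an $F$-finite local domain of characteristic $p$ with fraction field $K$. For $q=p^e$, let $a_e$ be the largest rank of a free summand of $R^{1/q}$. The $F$-signature
$$s(R)=\lim_{e\to\infty}\frac{a_e}{[K^{1/q}:K]}$$
exists by \cite{Tuc}, and it is positive exactly when $R$ is strongly $F$-regular \cite{AL}.

Meng \cite{Men} studied this invariant and the Hilbert--Kunz multiplicity of Fermat hypersurfaces as $p$ grows. For the cone over the Fermat hypersurface of degree $d\ge3$ in $\mathbb P^d$, he showed that the $F$-signature stays strictly below its limit $1/(2^{d-1}(d-1)!)$. Further limits are computed in \cite{CR}. Such computations are guided by the idea that the $F$-signature is a characteristic $p$ counterpart of the volume of a klt singularity or a Fano variety. In support of this idea, the reductions of a complex klt singularity are now known to have $F$-signatures bounded away from zero \cite{AA}; see also \cite{LP,LuP}.

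In characteristic zero, klt singularities and Fano varieties obey two structure theorems: finite generation \cite{BCHM} and boundedness \cite{Bir,Jia}. Their proofs use resolution of singularities and the minimal model program, which are not available in characteristic $p$ in general. One would like to know whether the $F$-signature can replace these tools, and which other conditions make it positive.

\subsection{Conjectures for $F$-regular rings}
The first question is usually put as follows; see \cite{AP,DST}.

\begin{conjecture}\label{conj fg}
If $R$ is an $F$-finite strongly $F$-regular domain and $D$ is a Weil divisor on $\Spec R$, then $\bigoplus_{m\ge0}R(mD)$ is a finitely generated $R$-algebra.
\end{conjecture}

The earlier cases known to us include surfaces, and threefolds of characteristic $p>5$, where the minimal model program applies \cite{AP}. Datta, Schwede and Tucker \cite{DST} proposed a broader principle: a subring of a function field with the splitting property of a strongly $F$-regular ring should be Noetherian. They proved this for monoid algebras.

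A Noetherian domain is a \emph{splinter} if it is a direct summand of each of its module-finite extensions. It is \emph{weakly $F$-regular} if all its ideals are tightly closed. Strongly $F$-regular rings are weakly $F$-regular, and weakly $F$-regular rings are splinters. The second question goes back to Hochster and Huneke \cite{HH94}.

\begin{conjecture}\label{conj splinter}
An $F$-finite splinter of characteristic $p$ is weakly $F$-regular.
\end{conjecture}

This holds for Gorenstein rings \cite{HH94}, for $\mathbb Q$-Gorenstein rings \cite{Sin}, and for rings whose anticanonical algebra is finitely generated \cite{CEMS}. Its projective form predicts that a projective splinter has big anticanonical class \cite{BMP,KV}.

A related problem compares the tight closure $I^*$ with the plus closure $I^+=IR^+\cap R$. They agree for parameter ideals \cite{Smi94}, and for homogeneous ideals in two-dimensional graded domains over finite fields \cite{Bre}. Brenner and Monsky \cite{BM} separated them in a ring containing a transcendental field of characteristic $2$. That left the case of finitely generated algebras over a finite field.

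\subsection{Main results}
We prove Conjecture \ref{conj fg} and disprove Conjecture \ref{conj splinter}.

\begin{theoremA}[See Theorem \ref{thm sections}]
Let $X$ be a globally $F$-regular integral scheme of finite type over an $F$-finite Noetherian ring $R$. For any Weil divisors $D_1,\dots,D_r$ on $X$, the $R$-algebra
$$\bigoplus_{u\in\mathbb Z^r}H^0(X,\OO_X(u_1D_1+\dots+u_rD_r))$$
is finitely generated. In particular, Conjecture \ref{conj fg} holds.
\end{theoremA}

The proof bounds the degrees of the generators in terms of the $F$-signature. This gives a boundedness theorem that is uniform in $p$. By a Fano variety we mean a normal projective variety $X$ with $-K_X$ an ample $\mathbb Q$-Cartier divisor. Write $s(X)$ for the $F$-signature of $\bigoplus_{m\ge0}H^0(X,-mK_X)$ at its vertex. For the Fermat hypersurface above, this is the number studied in \cite{Men}.

\begin{theoremB}[See Theorem \ref{thm bounded}]
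Fix $n\ge1$ and $\epsilon>0$. The $n$-dimensional Fano varieties with $s(X)\ge\epsilon$, over all algebraically closed fields of all prime characteristics, are geometric fibers of one projective family of finite type over $\mathbb Z$. For $p\ge p_0(n,\epsilon)$, all of them lift to the Witt vectors.
\end{theoremB}

Thus a lower bound on the $F$-signature forces a Fano variety of large characteristic to come from characteristic zero. The third result shows that splinters form a strictly larger class.

\begin{theoremC}[See Theorems \ref{thm splinter} and \ref{thm finite field}]
Let $p$ be any prime.
\begin{enumerate}
\item There is a three-dimensional normal graded domain over $\overline{\mathbb F_p(t)}$, with an isolated singularity, that is a splinter and is not weakly $F$-regular. Its $F$-signature is zero.
\item There is a four-dimensional normal domain, finitely generated over $\mathbb F_p$, in which $I^+=I$ for every ideal $I$, while $I^*\neq I$ for some ideal $I$.
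\end{enumerate}
\end{theoremC}

\subsection{Central object: the splitting matrices}
Following \cite{DST}, call a domain $A$ of characteristic $p$ \emph{split $F$-regular} if for each $0\neq c\in A$ there are $q=p^e>1$ and an $A$-linear map $\phi:A^{1/q}\to A$ with $\phi(c^{1/q})=1$. No finiteness is assumed. Theorem A is deduced from the following answer to Hilbert's fourteenth problem for such rings.

\begin{theoremD}[See Theorem \ref{thm fg}]
Let $R$ be an $F$-finite Noetherian ring and let $T$ be a domain that is finitely generated over $R$. Every split $F$-regular $R$-subalgebra of $T$ is finitely generated over $R$.
\end{theoremD}

Take a free summand of $A^{1/q}$ with basis $b_\beta$ and coordinate maps $\pi_\alpha$. To $g\in A$ we attach the matrices $(\pi_\alpha(g^{j/q}b_\beta))$. If the summand has a proportion $s$ of the total rank, then more than $1/s$ copies of it, multiplied by different fractional powers of $g$, must be linearly dependent. The vanishing of the resulting determinant is a monic equation for $g$, and its coefficients come from elements of smaller degree.

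Two ingredients are borrowed. The construction of large free summands adapts the known proofs that the $F$-signature is positive \cite{AL,PT}. The degree estimate for the maps $\pi_\alpha$ is the gauge argument of Anderson and Blickle \cite{And,Bli}.

\subsection{A splinter arising from connectedness}
The ring in Theorem C(1) is a cone over the blow-up $X$ of $\mathbb P^2$ in nine independent points of an ordinary cubic $C$. Krah and Vial \cite{KV} showed that nine points on a smooth cubic over $\overline{\mathbb F}_p$ do not give a splinter. The difference here is that the normal bundle of $C$ has infinite order.

A finite extension that does not split would have to trivialize the \'etale $\mathbb Z/p$-cover of $C$. We rule this out with a connectedness theorem. Its geometric core is Totaro's argument on three disjoint divisors \cite{Tot}; see \cite{BPS} for characteristic $p$. The passage between connectedness and algebraicity of formal functions follows the circle of ideas in \cite{BS}.

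\subsection{Other results proved}
\begin{enumerate}
\item (Corollary \ref{cor nef}) Nef line bundles on a projective globally $F$-regular variety are semiample. If the variety is $\mathbb Q$-factorial, it is a Mori dream space.
\item (Corollary \ref{cor surface}) There is a smooth projective surface that is a splinter and whose anticanonical class is not big. Moreover, Conjecture \ref{conj fg} fails for splinters.
\end{enumerate}
We do not decide whether weakly $F$-regular rings are strongly $F$-regular. We also leave open the conjecture of \cite{DST} for rings that are not contained in a finitely generated algebra.

\subsection{The outline of the paper}
Section \ref{sec systems} constructs large free summands and proves the determinant identity. Section \ref{sec fg} proves Theorems D and A, and Section \ref{sec bounded} proves Theorem B. Section \ref{sec splinter} proves Theorem C and can be read on its own.

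\section{Splitting systems}\label{sec systems}
Throughout this section, $A$ is a domain of characteristic $p$, possibly not Noetherian, and its fraction field $K$ satisfies $[K^{1/p}:K]=p^n<\infty$. The letter $q$ always denotes a power of $p$. Every $A$-linear map $A^{1/q}\to A$ extends uniquely to a $K$-linear map $K^{1/q}\to K$.

\subsection{Large free summands}
\begin{definition}
A \textbf{splitting system} of level $q$ and size $a$ consists of elements $b_1,\dots,b_a\in A^{1/q}$ and maps $\pi_1,\dots,\pi_a\in\Hom_A(A^{1/q},A)$ with $\pi_\alpha(b_\beta)=\delta_{\alpha\beta}$.
\end{definition}

\begin{proposition}\label{prop positive}
If $A$ is split $F$-regular, there is $q_0$ such that for every $q$ there is a splitting system of level $qq_0$ and size $q^n$.
\end{proposition}
\begin{proof}
Choose a $p$-basis $x_1,\dots,x_n$ of $K$ inside $A$. The monomials $x^{\alpha/q}$ with $0\le\alpha_i<q$ form a $K$-basis of $K^{1/q}$ and an $A$-basis of $A[x^{1/q}]$. Let $\ell_{\alpha,q}:K^{1/q}\to K$ be the coordinate maps.

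There is a nonzero $A$-linear map $\psi:A^{1/p}\to A$. The space $\Hom_K(K^{1/p},K)$ is one-dimensional over $K^{1/p}$, so $\ell_{\alpha,p}=\psi(y_\alpha\,\cdot\,)$ for some $y_\alpha\in K^{1/p}$. Choose $0\ne c\in A$ with $cy_\alpha\in A^{1/p}$ for all $\alpha$. Then $cA^{1/p}\subset A[x^{1/p}]$. Taking roots of this inclusion and iterating gives
$$c^{1+1/p+\dots+1/p^{e-1}}A^{1/p^e}\subset A[x^{1/p^e}].$$
The exponent is less than $2$. Hence $c^2\ell_{\alpha,q}$ maps $A^{1/q}$ into $A$ for every $q$.

Choose $q_0$ and $\phi:A^{1/q_0}\to A$ with $\phi(c^{2/q_0})=1$. Let $\pi_\alpha$ be the composite
$$A^{1/qq_0}\xrightarrow{\ (c^2\ell_{\alpha,q})^{1/q_0}\ }A^{1/q_0}\xrightarrow{\ \phi\ }A,$$
and let $b_\beta=x^{\beta/qq_0}$. Then $\pi_\alpha(b_\beta)=\phi(c^{2/q_0})\delta_{\alpha\beta}=\delta_{\alpha\beta}$.
\end{proof}

\subsection{The determinant identity}
Fix a splitting system of level $q$ and size $a$. For $g\in A$ and an integer $j\ge0$, define the $a\times a$ matrix
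$$G(j)=\big(\pi_\alpha(g^{j/q}b_\beta)\big)_{\alpha,\beta}.$$
Its entries lie in $A$. We have $G(0)=\mathbf I$ and $G(q+j)=gG(j)$.

\begin{proposition}\label{prop det}
Let $0\le t_1<\dots<t_\lambda<q$ be integers, and suppose $\lambda a>q^n$. Then $g$ is integral over the subring generated by the entries of the matrices
$$G(t_j-t_i)\quad\text{and}\quad G(q-t_j+t_i),\qquad 1\le i<j\le\lambda.$$
\end{proposition}
\begin{proof}
Pair the $\lambda a$ functionals $\pi_\alpha(g^{(q-t_i)/q}\,\cdot\,)$ on $K^{1/q}$ with the $\lambda a$ vectors $g^{t_j/q}b_\beta$. The resulting matrix $\mathbf H$ has $(i,j)$ block $G(q-t_i+t_j)$. Since $K^{1/q}$ has dimension $q^n<\lambda a$ over $K$, we have $\det\mathbf H=0$.

For $j\ge i$ the $(i,j)$ block equals $gG(t_j-t_i)$. Thus $\mathbf H=g\mathbf U+\mathbf L$, where $\mathbf U$ is block upper triangular with identity blocks on the diagonal, and $\mathbf L$ is strictly block lower triangular. Both matrices have entries in the stated subring. So does $\mathbf U^{-1}$, because $\mathbf U$ is unipotent. Now
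$$\det(g\mathbf I+\mathbf U^{-1}\mathbf L)=0$$
is a monic equation for $g$ over that subring.
\end{proof}

\section{Finite generation}\label{sec fg}
\subsection{Subalgebras of finitely generated algebras}
\begin{theorem}\label{thm fg}
Let $R$ be an $F$-finite Noetherian ring, $T$ a domain finitely generated over $R$, and $A\subset T$ a split $F$-regular $R$-subalgebra. Then $A$ is finitely generated over $R$.
\end{theorem}
\begin{proof}
Replacing $R$ by its image, assume $R\subset A$. The field $K=\Frac A$ is a subfield of $\Frac T$, so it is finitely generated over $\Frac R$. In particular $[K^{1/p}:K]=p^n$ is finite.

\textbf{Step 1.} We reduce to the case $T=A_c$. Choose a finitely generated $R$-subalgebra $A'\subset A$ with fraction field $K$. By generic freeness, $T_c$ is faithfully flat over $A'_c$ for some $0\ne c\in A'$. Hence $A_c\subset T_c\cap K=A'_c$. So $A_c$ is finitely generated, and we replace $T$ by it. Every $A$-linear map $A^{1/q}\to A$ now extends to a $T$-linear map $T^{1/q}\to T$.

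\textbf{Step 2.} By Proposition \ref{prop positive}, for every large $q$ there is a splitting system of level $q$ and size $a=q^n/q_0^n$. Fix one with $q>q_0^n$, so that $qa>q^n$. Apply Proposition \ref{prop det} with $\lambda=q$ and $t_i=i-1$. It shows that every $g\in A$ is integral over the ring generated by the elements
\begin{equation}\label{eq entries}
\pi_\alpha(g^{j/q}b_\beta)\in A,\qquad 1\le j\le q-1.
\end{equation}

\textbf{Step 3.} Write $T=R[y_1,\dots,y_r]$. Let $T_m$ be the $R$-span of the monomials in the $y_i$ of degree at most $m$. Let $\rho_1,\dots,\rho_l$ generate $R^{1/q}$ as an $R$-module. If $h\in T_m$, division of exponents by $q$ gives
$$h^{1/q}\in\sum_{i}\ \sum_{0\le\gamma_1,\dots,\gamma_r<q}T_{m/q}\cdot\rho_iy^{\gamma/q}.$$
Choose an integer $\kappa$ such that the finitely many elements $\pi_\alpha(\rho_iy^{\gamma/q}b_\beta)$ lie in $T_\kappa$. Then $\pi_\alpha(h^{1/q}b_\beta)\in T_{m/q+\kappa}$ for all $h\in T_m$.

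If $g\in A\cap T_m$, then $g^j\in T_{jm}$. So the elements \eqref{eq entries} lie in $A\cap T_{(1-1/q)m+\kappa}$. For an integer $m>q\kappa$, this is contained in $A\cap T_{m-1}$.

\textbf{Step 4.} The $R$-module $A\cap T_{q\kappa}$ is finitely generated. Let $A''$ be the algebra it generates over $A'$. By Steps 2 and 3 and induction on $m$, the ring $A$ is integral over $A''$. The ring $A''$ is Noetherian and $F$-finite, hence excellent \cite{Kun}, and it has fraction field $K$. So its normalization is a finite $A''$-module, and so is the submodule $A$.
\end{proof}

\subsection{Multi-section rings}
A normal integral $F$-finite scheme $X$ is \emph{globally $F$-regular} if for each effective Weil divisor $E$ the map $\OO_X\to F^e_*\OO_X(E)$ splits for some $e\ge1$ \cite{SS}. It then splits for all larger $e$, by composition with a Frobenius splitting. An affine scheme is globally $F$-regular exactly when its ring is strongly $F$-regular.

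\begin{theorem}\label{thm sections}
Let $X$ be a globally $F$-regular integral scheme of finite type over an $F$-finite Noetherian ring $R$. Let $D_1,\dots,D_r$ be Weil divisors, and write $uD=\sum u_iD_i$. For $\Gamma=\mathbb Z^r$ or $\Gamma=\mathbb N^r$, the $R$-algebra
$$A=\bigoplus_{u\in\Gamma}H^0(X,\OO_X(uD))\,t^u$$
is finitely generated.
\end{theorem}
\begin{proof}
Let $V\subset X$ be a nonempty affine open set that misses all the $D_i$. Then $A\subset\OO(V)[t_1^{\pm1},\dots,t_r^{\pm1}]$. By Theorem \ref{thm fg}, it suffices to show that $A$ is split $F$-regular.

Let $0\ne c=\sum c_ut^u\in A$, and fix $v$ with $c_v\ne0$. The divisor $E=\operatorname{div}(c_v)+vD$ is effective. Take $q=p^e$ so large that $q>\max|v_i|$, the exponents occurring in $c$ are distinct modulo $q$, and $\OO_X\to F^e_*\OO_X(E)$ splits. View the splitting as a map $\phi:K(X)^{1/q}\to K(X)$ with $\phi(1)=1$. For $h\in H^0(X,\OO_X(uD))$, define
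$$\Phi(h^{1/q}t^{u/q})=\begin{cases}\phi\big((h/c_v)^{1/q}\big)\,t^{w}&\text{if }u=v+qw\text{ with }w\in\mathbb Z^r,\\0&\text{otherwise.}\end{cases}$$
In the first case $w\in\Gamma$, and $h/c_v$ is a section of $\OO_X(E+qwD)$. At each point of codimension one, $wD$ is principal. Checking at these points shows that $\phi((h/c_v)^{1/q})$ is a section of $\OO_X(wD)$. So $\Phi:A^{1/q}\to A$ is a well-defined $A$-linear map, and $\Phi(c^{1/q})=1$.
\end{proof}

Taking $X=\Spec R$ and $r=1$ proves Conjecture \ref{conj fg}.

\begin{lemma}\label{lem nef}
Let $M$ be a nef line bundle and $L$ an ample line bundle on a projective variety $X$ over an algebraically closed field. If $\bigoplus_{i,j\ge0}H^0(X,M^i\otimes L^j)$ is finitely generated, then $M$ is semiample.
\end{lemma}
\begin{proof}
Fix a closed point $x$. Consider the pairs $(i,j)$ for which $M^i\otimes L^j$ has a section not vanishing at $x$. They form a monoid, generated by the degrees of those homogeneous generators that do not vanish at $x$. The cone spanned by this monoid is therefore closed and rational. It contains every $(i,j)\in\mathbb N^2$ with $j>0$, since the corresponding bundle is ample. So it contains $(1,0)$, and some power of $M$ has a section not vanishing at $x$. Quasi-compactness gives one power that works for all $x$.
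\end{proof}

\begin{corollary}\label{cor nef}
Let $X$ be a projective globally $F$-regular variety over an algebraically closed field. Every nef line bundle on $X$ is semiample. If $X$ is $\mathbb Q$-factorial, then its Picard group and its Cox ring are finitely generated, that is, $X$ is a Mori dream space.
\end{corollary}
\begin{proof}
The first claim follows from Theorem \ref{thm sections} and Lemma \ref{lem nef}. By \cite{Smi00}, nef line bundles on $X$ have no higher cohomology. In particular $H^1(X,\OO_X)=0$, so $\Pic X$ is finitely generated. Apply Theorem \ref{thm sections} to divisors that form a basis of $\Pic(X)\otimes\mathbb Q$.
\end{proof}

\section{Boundedness of Fano varieties}\label{sec bounded}
\subsection{Settings}
\begin{settings}\label{set fano}
Let $X$ be a Fano variety of dimension $n\ge1$ over an algebraically closed field $k$ of characteristic $p$. Put $A=\bigoplus_{m\ge0}H^0(X,-mK_X)$ and $d=n+1$, and let $\m$ be the irrelevant ideal. Assume $s(X)=s(A_\m)\ge\epsilon>0$. Set
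$$\lambda=\lfloor1/\epsilon\rfloor+1,\qquad\mu=\lfloor2/\epsilon\rfloor+1.$$
\end{settings}

The ring $A^{1/q}$ is graded by $\frac1q\mathbb Z$ and has rank $q^d$ over $A$. Let $J_e$ be the homogeneous ideal of those $h\in A^{1/q}$ that every $A$-linear map $A^{1/q}\to A$ sends into $\m$. Then $\dim_kA^{1/q}/J_e=a_e$. A maximal graded free summand gives a homogeneous splitting system of size $a_e$, and $a_e/q^d\to s(X)$.

By \cite{Wat}, $\omega_A=\bigoplus_mH^0(X,K_X-mK_X)=A(-1)$. Duality gives $\Hom_A(A^{1/q},A)\cong\omega_A^{1/q}(1)$, which lives in degrees greater than $-1$. Since $\pi_\alpha$ has degree $-\deg b_\alpha$, we get
\begin{equation}\label{eq degrees}
0\le\deg b_\alpha<1.
\end{equation}

\subsection{Effective bounds}
\begin{proposition}\label{prop free}
Under Settings \ref{set fano}, $A$ is integral over the subalgebra generated in degrees at most $\lambda$. In particular, $-\lambda!\,K_X$ is Cartier and base point free.
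\end{proposition}
\begin{proof}
Let $g$ be homogeneous of degree $m>\lambda$. For large $q$ we have $\lambda a_e>q^d$. Apply Proposition \ref{prop det} with $t_i=\lfloor(i-1)q/\lambda\rfloor$. Each matrix $G(j)$ that occurs has $j/q\le1-1/\lambda+1/q$. By \eqref{eq degrees}, its entries are homogeneous of degree at most
$$(1-1/\lambda+1/q)m+1.$$
This is less than $m$ for large $q$. Induction on $m$ proves the first claim.

It follows that every point of $X=\operatorname{Proj}A$ lies in $D_+(g)$ for some homogeneous $g$ of positive degree at most $\lambda$. A power of $g$ defines a member of $|-\lambda!\,K_X|$ that misses this point.
\end{proof}

\begin{proposition}\label{prop volume}
Under Settings \ref{set fano}, $(-K_X)^n\le d!\,(2\mu)^d$.
\end{proposition}
\begin{proof}
Take $q>\mu$ so large that $\mu a_e/2>q^d$. We claim that $J_e$ has no nonzero homogeneous element of degree at most $1/(2\mu)$.

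Suppose $h$ is such an element. By \eqref{eq degrees}, we can keep at least half of the indices $\alpha$ so that the degrees of the remaining $b_\alpha$ differ by less than $1/2$. Form the block matrix with entries
$$\pi_\alpha(h^{q-i}\cdot h^jb_\beta),\qquad 0\le i,j<\mu.$$
Its diagonal blocks are $h^q\mathbf I$. For $j>i$ its entries are $h^q\pi_\alpha(h^{j-i}b_\beta)$. The second factor lies in $\m$ and has degree less than $1$, so it is zero. The matrix is therefore nonsingular. But its size is at least $\mu a_e/2>q^d$, and it factors through a vector space of dimension $q^d$. This proves the claim.

We finish as in the estimates of Pande \cite{Pan} for the Frobenius $\alpha$-invariant. The claim gives
$$\sum_{j\le q/(2\mu)}\dim_kA_j\le a_e\le q^d.$$
The left side is asymptotic to $(-K_X)^n(q/2\mu)^d/d!$ as $q\to\infty$.
\end{proof}

\begin{theorem}\label{thm bounded}
For fixed $n$ and $\epsilon$, all varieties in Settings \ref{set fano} correspond to geometric points of one finite union of Hilbert schemes over $\mathbb Z$. There is $p_0(n,\epsilon)$ such that, for $p\ge p_0$, each of them is the special fiber of a flat projective scheme over $W(k)$.
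\end{theorem}
\begin{proof}
Since $s(X)>0$, the ring $A$ and its Veronese subrings are strongly $F$-regular. So $X$ is globally $F$-regular \cite{SS}, and nef line bundles have no higher cohomology \cite{Smi00}.

By Proposition \ref{prop free}, $M=\OO_X(-\lambda!\,K_X)$ is ample and globally generated. The vanishing shows that $M^{\otimes n}$ is $0$-regular with respect to $M$. Hence $H=M^{\otimes(n+1)}$ is very ample \cite[Example 1.8.22]{Laz}. Its degree $(H^n)$ is bounded by Proposition \ref{prop volume}. For $1\le j\le n+1$ we have
$$0\le\chi(X,H^{\otimes j})=h^0(X,H^{\otimes j})\le j^n(H^n)+n.$$
So there are finitely many possibilities for the Hilbert polynomial and for the dimension of the ambient projective space. Let $\mathcal H$ be the union of the corresponding Hilbert schemes.

Stratify $\mathcal H_{\mathbb Q}$ by smooth locally closed subschemes, and spread out the strata. For large $p$, every $k$-point of $\mathcal H$ lies on a subscheme that is smooth over $\mathbb Z$. It therefore lifts to a $W(k)$-point.
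\end{proof}

\section{A splinter that is not $F$-regular}\label{sec splinter}
\subsection{Settings}
\begin{settings}\label{set nine}
Let $k$ be an algebraically closed field of characteristic $p$, and let $C\subset\mathbb P^2_k$ be a smooth ordinary cubic. Let $z_1,\dots,z_9\in C$ be points such that $\OO_C(1),\OO_C(z_1),\dots,\OO_C(z_9)$ are linearly independent in $\Pic C$. Let $X$ be the blow-up of these points, and identify $C$ with its strict transform. Choose a very ample line bundle $L$ with $H^i(X,L^m)=0$ for all $i,m\ge1$. Put
$$R=\bigoplus_{m\ge0}H^0(X,L^m),\qquad\widehat R=\prod_{m\ge0}R_m.$$
\end{settings}

\begin{example}\label{ex points}
Let $C$ be an ordinary Weierstrass cubic over a finite field $\mathbb F$. After enlarging $\mathbb F$, choose a smooth geometrically connected curve $\Delta\subset C^9$ that is a complete intersection of ample divisors. Let $k$ be an algebraic closure of $\mathbb F(\Delta)$, so that $k\cong\overline{\mathbb F_p(t)}$. The nine projections define points $z_i\in C(k)$.

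A nontrivial relation in $\Pic C_k$ would put $\Delta$ in the kernel of a nonzero homomorphism $C^9\to C$. Then $\Delta$ would miss the other fibers of this map. But $\Delta$ meets every divisor. So Settings \ref{set nine} can be realized for every $p$.
\end{example}

In Settings \ref{set nine} we have $\omega_X=\OO_X(-C)$ and $C^2=0$, and the restriction $\Pic X\to\Pic C$ is injective. This has three consequences.
\begin{enumerate}
\item[(a)] The normal bundle $\mathcal N=\OO_C(C)$ has degree zero and infinite order.
\item[(b)] Every curve on $X$ meets $C$.
\item[(c)] If $Y$ is normal and integral, and $Y\to X$ is finite and \'etale over every point of $C$, then $Y=X$.
\end{enumerate}
For (c), purity of the branch locus and (b) show that $Y\to X$ is \'etale, and a smooth projective rational surface is simply connected.

Since $C$ is ordinary, there is a nonzero class $\theta\in H^1_{\text{\'et}}(C,\mathbb Z/p)$. Let $C'\to C$ be the corresponding connected \'etale cover. Let $C_n\subset X$ be the subscheme defined by the divisor $nC$, and let $C'_n\to C_n$ be the unique \'etale cover extending $C'\to C$.

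\subsection{Finite covers of $X$}
\begin{proposition}\label{prop connected}
If $Y$ is normal and integral and $Y\to X$ is a finite, generically Galois cover, then the preimage of $C$ is connected.
\end{proposition}
\begin{proof}
The Galois group permutes the connected components of the preimage transitively. Let $r$ be their number.

Suppose $r=2$. The quotient of $Y$ by the stabilizer of a component is a Galois double cover of $X$. Its involution has no fixed point over $C$. So it is \'etale over $C$, contrary to (c).

Suppose $r\ge3$. Let $\widetilde Y\to Y$ be a resolution and let $\rho:\widetilde Y\to X$ be the composite. Decompose $\rho^*C=F_1+\dots+F_r$ into connected components. Each $F_i$ contains an integral curve $\Gamma_i$ that maps onto $C$. On the normalization of $\Gamma_i$, the bundle $\OO(F_i)$ is the pullback of $\mathcal N$, so it has infinite order.

We have $F_i\cdot F_j=0$ for all $i,j$. By the Hodge index theorem the $F_i$ are numerically proportional. So $M=\OO(aF_1-bF_2)$ lies in the abelian variety $P=\Pic^0(\widetilde Y)_{\mathrm{red}}$ for some $a,b>0$. The bundle $M$ has infinite order, as we see on $\Gamma_1$, and it is trivial near $F_3$.

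Hence the restriction of $P$ to the normalizations of the components of $F_3$ has a kernel of positive dimension. Let $P_0$ be a nonzero abelian subvariety of this kernel. The Albanese map induces a nonconstant morphism $\widetilde Y\to P_0^\vee$ that contracts every component of $F_3$. Let $H$ be the pullback of an ample divisor. Then $H\cdot F_3=F_3^2=0$, and the Hodge index theorem gives $H^2=0$. So the Stein factorization is a fibration over a curve, and $F_3$ lies in a fiber. Since $F_3^2=0$, Zariski's lemma shows that $F_3$ is a rational multiple of that fiber. Then $\OO(F_3)$ has finite order on $\Gamma_3$, a contradiction.
\end{proof}

\begin{corollary}\label{cor lift}
Let $Y\to X$ be finite and surjective, with $Y$ normal and integral. Suppose that $C'\to X$ lifts to a morphism $C'\to Y$ whose image lies in the \'etale locus of $Y\to X$. Then $Y=X$.
\end{corollary}
\begin{proof}
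The cover is generically separable. Proposition \ref{prop connected}, applied to its Galois closure, shows that the preimage of $C$ in $Y$ is connected. This preimage is smooth along the image of $C'$. So the image of $C'$ is a connected component of the preimage, and hence all of it. Now apply (c).
\end{proof}

\subsection{Formal functions}
The sheaf $\OO_{C'_n}$ is filtered by the pullbacks of the degree zero bundles $\mathcal N^{-j}$. Therefore
\begin{equation}\label{eq negative}
H^0(C'_n,L^m)=0\qquad\text{for }m<0.
\end{equation}
Define
$$\Lambda_m=\varprojlim_nH^0(C'_n,L^m),\qquad\Lambda=\prod_{m\ge0}\Lambda_m.$$
The ring $\Lambda$ contains $\widehat R$.

\begin{proposition}\label{prop closed}
$\widehat R$ is integrally closed in $\Lambda$.
\end{proposition}
\begin{proof}
For an affine open set $V\subset X$ that meets $C$, put $B_V=\varprojlim_n\OO(C'_n\times_XV)$. This ring is finite and \'etale over the completion of $\OO(V)$ along $C$, and it is connected. So it is a regular domain. Its completion at a closed point $x'\in C'$ over $x\in C$ is $\widehat\OO_{X,x}$. The schemes $C'_n$ are irreducible and have no embedded points, so the restriction maps between the $B_V$ are injective. Let $\Omega$ be the union of their fraction fields. A rational trivialization of $L$ identifies each $\Lambda_m$ with a subspace of $\Omega$, contained in $\Frac B_V$ for every $V$ on which $L$ is trivial.

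Suppose $z\in\Lambda\setminus\widehat R$ is integral over $\widehat R$. After subtracting an element of $R$, we may assume that its lowest homogeneous component $z_m$ is not in $R_m$. Take an integral equation $\sum r_iz^i=0$, and look at its component in degree $\min_i(\operatorname{ord}r_i+im)$. This is a nontrivial polynomial relation for $z_m$ over $R$. So $z_m\in\Omega$ is algebraic over $k(X)$.

Let $Y$ be the normalization of $X$ in $k(X)(z_m)$. Since $B_V$ is normal, it contains the integral closure of $\OO(V)$ in this field. These inclusions glue to a morphism $C'\to Y$ over $X$. If a closed point $x'$ maps to $y\in Y$ and $x\in X$, we obtain maps
$$\widehat\OO_{X,x}\to\widehat\OO_{Y,y}\to\widehat\OO_{X,x}$$
whose composite is the identity. The middle ring is a two-dimensional domain, because $Y$ is normal and excellent. So the second map, being surjective, is an isomorphism. Thus $Y\to X$ is \'etale at $y$.

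Corollary \ref{cor lift} gives $Y=X$, so $z_m$ is a rational section of $L^m$. It has no pole at any $x\in C$, because it is regular after completion at $x$. By (b) it has no pole at all. Hence $z_m\in R_m$, a contradiction.
\end{proof}

\subsection{The cone is a splinter}
Let $U$ be the punctured spectrum of the normal local domain $\widehat R$. It is a regular scheme of dimension two, with a natural map $\sigma:U\to X$. The punctured spectrum of $R$ is $\Spec_X\bigoplus_{m\in\mathbb Z}L^m$. So flat base change gives, for coherent $\mathcal F$ on $X$,
\begin{equation}\label{eq cohomology}
H^i(U,\sigma^*\mathcal F)=\widehat R\otimes_R\bigoplus_{m\in\mathbb Z}H^i(X,\mathcal F\otimes L^m).
\end{equation}
For a module-finite extension $\widehat R\subset S$, let $U_S$ be the preimage of $U$ in $\Spec S$.

\begin{proposition}\label{prop local}
If $S$ is a normal domain that is a module-finite extension of $\widehat R$, then $U_S\times_XC'$ is connected.
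\end{proposition}
\begin{proof}
A purely inseparable extension of normal domains induces a universal homeomorphism. So we may assume that $\Frac S$ is separable over $\Frac\widehat R$. Choose a primitive element $s\in S$, with minimal polynomial $f\in\widehat R[t]$. The map $U_S\to U$ is finite and flat, since $U_S$ is Cohen--Macaulay and $U$ is regular. The characteristic polynomial of $s$ for this map is $f$.

Put $Z_n=U\times_XC'_n$. By \eqref{eq negative} and \eqref{eq cohomology},
$$H^0(Z_n,\OO)=\prod_{m\ge0}H^0(C'_n,L^m).$$
So $\varprojlim H^0(Z_n,\OO)=\Lambda$. Also $H^0(Z_1,\OO)$ is a domain, so $Z_1$ is connected.

Suppose that $U_S\times_XC'=U_S\times_UZ_1$ is disconnected. Then the schemes $U_S\times_UZ_n$ split compatibly into two pieces, each finite and flat of constant positive degree over $Z_n$. The characteristic polynomials of $s$ on the two pieces give a factorization $f=f_1f_2$ in $\Lambda[t]$, with $f_1,f_2$ monic of positive degree. The coefficients of a monic factor of $f$ are integral over $\widehat R$. By Proposition \ref{prop closed} they lie in $\widehat R$. This contradicts the irreducibility of $f$.
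\end{proof}

\begin{theorem}\label{thm splinter}
Under Settings \ref{set nine}, $\widehat R$ and $R$ are splinters.
\end{theorem}
\begin{proof}
By \eqref{eq cohomology} and Serre duality, the module
$$E=H^2(U,\sigma^*\omega_X)=\bigoplus_mH^2(X,\omega_X\otimes L^m)$$
is the injective hull of the residue field, with socle $H^2(X,\omega_X)$. Let $\xi\in H^1(C,\OO_C)$ be the image of $\theta$. It is nonzero by the Artin--Schreier sequence. Since $H^1(X,\OO_X)=0$, the connecting map of
\begin{equation}\label{eq adjunction}
0\to\omega_X\to\OO_X\to\OO_C\to0
\end{equation}
sends $\xi$ to a generator $\eta$ of the socle.

Suppose that some module-finite extension $\widehat R\subset S$ does not split. Passing to a quotient and normalizing, we may assume that $S$ is a normal domain. Then $E\to E\otimes S$ is not injective, so it kills $\eta$. Hence the pullback of $\eta$ to $U_S$ is zero.

Put $\Sigma=U_S\times_XC$. The pullback of \eqref{eq adjunction} to $U_S$ is exact. So the image of $\xi$ in $H^1(\Sigma,\OO_\Sigma)$ comes from $H^1(U_S,\OO)=H^2_\m(S)$. By \cite{HH92}, the absolute integral closure of $\widehat R$ is a big Cohen--Macaulay algebra, so its local cohomology vanishes in degree two. After enlarging $S$ to another normal finite extension domain, we may therefore assume that $\xi$ maps to zero in $H^1(\Sigma,\OO_\Sigma)$.

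The scheme $\Sigma$ is a Cartier divisor in the normal scheme $U_S$. So the closure in $\Spec S$ of each of its associated points has dimension two. By Grothendieck's finiteness theorem \cite[Expos\'e VIII]{SGA2}, $H^0(\Sigma,\OO_\Sigma)$ is a finite $\widehat R$-algebra. It is thus a product of complete local rings with residue field $k$, and $x\mapsto x^p-x$ is surjective on it. The Artin--Schreier sequence now shows that
$$H^1_{\text{\'et}}(\Sigma,\mathbb Z/p)\to H^1(\Sigma,\OO_\Sigma)$$
is injective. Hence $\theta$ pulls back to zero on $\Sigma$. This means that $U_S\times_XC'$ is a disjoint union of $p$ copies of $\Sigma$, contrary to Proposition \ref{prop local}. So $\widehat R$ is a splinter.

The splinter property descends along faithfully flat maps and can be checked locally. Away from its vertex $R$ is regular, and regular rings of characteristic $p$ are splinters. So $R$ is a splinter.
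\end{proof}

\subsection{Failure of $F$-regularity}
We work over a base ring, so that the result also applies over finite fields.

\begin{proposition}\label{prop not regular}
Let $B$ be a regular $F$-finite domain. Let $\mathcal X$ be the blow-up of $\mathbb P^2_B$ along nine disjoint sections of a smooth relative cubic, and let $\mathcal C$ be the strict transform of the cubic. Let $\mathcal L$ be very ample over $B$, with $H^i(\mathcal X,\mathcal L^m)=0$ for all $i,m\ge1$. Then $\mathcal R=\bigoplus_{m\ge0}H^0(\mathcal X,\mathcal L^m)$ is not weakly $F$-regular.
\end{proposition}
\begin{proof}
Put $\omega=\OO(-\mathcal C)$. On a geometric fiber, $C$ is nef and $((q-1)C-L)\cdot C<0$. So the divisor $(q-1)C-L$ has no sections. Serre duality on the fibers and base change for the top cohomology give
\begin{equation}\label{eq vanishing}
H^2(\mathcal X,\omega^q\otimes\mathcal L)=0\quad\text{for all }q,\qquad H^2(\mathcal X,\omega)\ne0.
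\end{equation}

Resolve $\omega^{-1}$ for three steps by sums of negative powers of $\mathcal L$, and dualize. We obtain exact sequences of vector bundles
$$0\to\omega\to\mathcal P_1\to\mathcal G\to0,\qquad0\to\mathcal G\to\mathcal P_2\to\mathcal Q\to0,$$
and a subbundle inclusion $\mathcal Q\subset\mathcal P_3$, where each $\mathcal P_j$ is a sum of positive powers of $\mathcal L$. The cokernel of $H^0(\mathcal P_2)\to H^0(\mathcal Q)$ is $H^1(\mathcal G)\cong H^2(\omega)\neq0$. Choose $u\in H^0(\mathcal Q)$ outside the image.

The modules $M_j=\bigoplus_mH^0(\mathcal P_j\otimes\mathcal L^m)$ are finite and free over $\mathcal R$. Let $N$ be the image of $M_2\to M_3$. Then $u\in M_3\setminus N$.

Fix $0\ne c\in\mathcal R_1$. Both sequences remain exact after Frobenius pullback. By \eqref{eq vanishing} and the hypothesis on $\mathcal L$, we have $H^1(F^{e*}\mathcal G\otimes\mathcal L)=0$. So the section $cu^q$ of $F^{e*}\mathcal Q\otimes\mathcal L$ lifts to $F^{e*}\mathcal P_2\otimes\mathcal L$. In other words, $cu^q\in N^{[q]}$ for every $q$. Thus $N$ is not tightly closed in $M_3$.

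In a weakly $F$-regular ring, every submodule of a finitely generated module is tightly closed \cite[Proposition 8.7]{HH90}. So $\mathcal R$ is not weakly $F$-regular.
\end{proof}

\begin{theorem}\label{thm finite field}
\begin{enumerate}
\item The splinter $R$ of Settings \ref{set nine} is not weakly $F$-regular, and its $F$-signature at the vertex is zero.
\item For every prime $p$, there is a four-dimensional normal domain, finitely generated over $\mathbb F_p$, that is a splinter and is not weakly $F$-regular. In it, $I^+\ne I^*$ for some ideal $I$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Apply Proposition \ref{prop not regular} with $B=k$. The vertex is the only singular point of $\Spec R$. So the local ring there is not strongly $F$-regular, and its $F$-signature is zero.

(2) In Example \ref{ex points}, let $\Spec B\subset\Delta$ be a nonempty affine open set on which the nine sections are disjoint. Form $\mathcal X$, $\mathcal L$ and $\mathcal R$ as in Proposition \ref{prop not regular}, taking for $\mathcal L$ a high power of an ample bundle. Then $\mathcal R$ is a normal domain of dimension four, finitely generated over $\mathbb F_p$. The ring $\mathcal R\otimes_Bk$ is a splinter by Theorem \ref{thm splinter}. By faithfully flat descent, so is $\mathcal R\otimes_B\Frac B$.

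Datta and Tucker \cite{DT} proved that the splinter locus of an $F$-finite Noetherian scheme is open. Its complement in $\Spec\mathcal R$ misses the generic fiber over $B$. By Chevalley's theorem, it lies over finitely many points of $\Spec B$. After removing these points, $\mathcal R$ is a splinter. Proposition \ref{prop not regular} still applies, so $I^*\ne I$ for some ideal $I$. In a splinter, $I^+=I$ for every ideal.
\end{proof}

\begin{corollary}\label{cor surface}
Under Settings \ref{set nine}, the map $\OO_X\to\pi_*\OO_Y$ splits for every finite surjective morphism $\pi:Y\to X$, although $-K_X$ is not big. The anticanonical algebra of the splinter $R$ is not finitely generated.
\end{corollary}
\begin{proof}
We may assume that $Y$ is integral. The finite extension $R\subset\bigoplus_{m\ge0}H^0(Y,\pi^*L^m)$ splits. The degree zero part of a splitting is again a splitting, and it sheafifies to the required map. The divisor $-K_X=C$ is nef with $C^2=0$, so it is not big.

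The anticanonical algebra of $R$ is $\bigoplus_{i\ge0,\,j\in\mathbb Z}H^0(X,\OO_X(iC)\otimes L^j)$. The terms with $j<0$ vanish because $C$ is nef and $C^2=0$. If this algebra were finitely generated, $C$ would be semiample by Lemma \ref{lem nef}. Then $\mathcal N$ would have finite order, contrary to (a).
\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[AA]{AA} R. Ajit and D. Apsley, \emph{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.
\bibitem[AL]{AL} I. Aberbach and G. Leuschke, \emph{The $F$-signature and strong $F$-regularity}, Math. Res. Lett. 10 (2003).
\bibitem[And]{And} G. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory 80 (2000).
\bibitem[AP]{AP} I. Aberbach and T. Polstra, \emph{Local cohomology bounds and the weak implies strong conjecture in dimension four}, J. Algebra 605 (2022).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
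\bibitem[Bir]{Bir} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
\bibitem[Bli]{Bli} M. Blickle, \emph{Test ideals via algebras of $p^{-e}$-linear maps}, J. Algebraic Geom. 22 (2013).
\bibitem[BM]{BM} H. Brenner and P. Monsky, \emph{Tight closure does not commute with localization}, Ann. of Math. 171 (2010).
\bibitem[BMP]{BMP} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES 138 (2023).
\bibitem[BPS]{BPS} F. Bogomolov, A. Pirutka and A. Silberstein, \emph{Families of disjoint divisors on varieties}, Eur. J. Math. 2 (2016).
\bibitem[Bre]{Bre} H. Brenner, \emph{Tight closure and plus closure in dimension two}, Amer. J. Math. 128 (2006).
\bibitem[BS]{BS} L. B\u adescu and M. Schneider, \emph{Formal functions, connectivity and homogeneous spaces}, in Algebraic Geometry, de Gruyter, 2002.
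\bibitem[CEMS]{CEMS} A. Chiecchio, F. Enescu, L. E. Miller and K. Schwede, \emph{Test ideals in rings with finitely generated anti-canonical algebras}, J. Inst. Math. Jussieu 17 (2018).
\bibitem[CR]{CR} J. Castillo-Rey, \emph{Limit $F$-invariants of the simple singularities and the Fermat hypersurfaces}, arXiv:2609.39133.
\bibitem[DST]{DST} R. Datta, K. Schwede and K. Tucker, \emph{Finite generation of split $F$-regular monoid algebras}, preprint, 2024.
\bibitem[DT]{DT} R. Datta and K. Tucker, \emph{Openness of splinter loci in prime characteristic}, J. Algebra 629 (2023).
\bibitem[HH90]{HH90} M. Hochster and C. Huneke, \emph{Tight closure, invariant theory, and the Brian\c con--Skoda theorem}, J. Amer. Math. Soc. 3 (1990).
\bibitem[HH92]{HH92} M. Hochster and C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992).
\bibitem[HH94]{HH94} M. Hochster and C. Huneke, \emph{Tight closure of parameter ideals and splitting in module-finite extensions}, J. Algebraic Geom. 3 (1994).
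\bibitem[Jia]{Jia} C. Jiang, \emph{Boundedness of $\mathbb Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Kun]{Kun} E. Kunz, \emph{On Noetherian rings of characteristic $p$}, Amer. J. Math. 98 (1976).
\bibitem[KV]{KV} J. Krah and C. Vial, \emph{On proper splinters in positive characteristic}, preprint, 2023.
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.
\bibitem[LP]{LP} Y. Liu and S. Pande, \emph{On positivity of the limit $F$-signature}, arXiv:2605.16636.
\bibitem[LuP]{LuP} H. Luo and T. Polstra, \emph{Uniform bounds of $F$-signature and effective ideal containments}, arXiv:2611.25974.
\bibitem[Men]{Men} C. Meng, \emph{Limits of $F$-invariants and Riemann--Stieltjes integral}, arXiv preprint, July 2025.
\bibitem[Pan]{Pan} S. Pande, \emph{A Frobenius version of Tian's alpha-invariant}, preprint, 2023.
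\bibitem[PT]{PT} T. Polstra and K. Tucker, \emph{$F$-signature and Hilbert--Kunz multiplicity: a combined approach and comparison}, Algebra Number Theory 12 (2018).
\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[Sin]{Sin} A. K. Singh, \emph{$\mathbb Q$-Gorenstein splinter rings of characteristic $p$ are $F$-regular}, Math. Proc. Cambridge Philos. Soc. 127 (1999).
\bibitem[Smi94]{Smi94} K. E. Smith, \emph{Tight closure of parameter ideals}, Invent. Math. 115 (1994).
\bibitem[Smi00]{Smi00} K. E. Smith, \emph{Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. 48 (2000).
\bibitem[SS]{SS} K. Schwede and K. E. Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).
\bibitem[Tot]{Tot} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).
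\bibitem[Tuc]{Tuc} K. Tucker, \emph{$F$-signature exists}, Invent. Math. 190 (2012).
\bibitem[Wat]{Wat} K.-i. Watanabe, \emph{Some remarks concerning Demazure's construction of normal graded rings}, Nagoya Math. J. 83 (1981).
\end{thebibliography}
\end{document}
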